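\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\PP{\mathbb P}
\def\bx{\mathbf x}
\def\by{\mathbf y}
\def\bz{\mathbf z}
\def\dH{\dim_{\mathcal H}}
\def\dP{\dim_{\mathcal P}}

\begin{document}

\title{Near-optimal exponents for the Erd\H os-Falconer simplex problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha_{k,d}$ be the dimensional threshold above which every compact set in $\R^d$ determines a positive measure set of congruence classes of $k$-simplices. The known upper bounds are of size $\frac{d+k}2+O(1)$, while Greenleaf, Iosevich, Liu and Palsson showed that $\alpha_{k,d}\ge\max\{k-1,\frac d2\}$. We prove that their lower bound is correct to within $1$ for all $k$ and $d$:
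$$\alpha_{k,d}\le\max\Big\{k,\ \frac d2+\frac{d+2k}{4d+2}\Big\}\le\max\Big\{k,\frac{d+1}2\Big\}.$$
The same exponent works for the distances to $k$ pinned points, and in that form it is sharp when $d\le 2k-1$. For sets of equal Hausdorff and packing dimension we reach Falconer's exponent $\frac d2$ whenever $d\ge2k$, and the exponent $k-1+\frac1{2k-d-1}$ when $d\le2k-2$.
\end{abstract}

\maketitle

\section{Introduction}

Falconer \cite{Falc85} asked how large the Hausdorff dimension of a compact set $E\subset\R^d$ must be for its distances to fill a set of positive length, and showed that no exponent below $\frac d2$ will do. After a long series of partial results, including \cite{DZ19,GIOW20,DORZ23}, the sufficiency of $\dH(E)>\frac d2$ was recently proved by OpenAI \cite{OAI26}; see also \cite{ILLLR26,BIY26}. Much less is known when pairs of points are replaced by simplices. We call a tuple of points \emph{nondegenerate} if it is affinely independent.

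\begin{definition}
Let $1\le k\le d$. The \emph{set of congruence classes of $k$-simplices} of a compact set $E\subset\R^d$ is
$$T_k(E)=\big\{(|x^i-x^l|)_{0\le i<l\le k}:\ (x^0,\dots,x^k)\in E^{k+1}\text{ nondegenerate}\big\}\subset\R^{\binom{k+1}2}.$$
Its image $S_k(E)$ in projective space is the \emph{set of similarity classes}. We write $\alpha_{k,d}$ for the infimum of those $\alpha$ such that $T_k(E)$ has positive Lebesgue measure whenever $\dH(E)>\alpha$.
\end{definition}

Improving on \cite{GI12,GGIP15}, Greenleaf, Iosevich, Liu and Palsson \cite{GILP15} proved that
\begin{equation}\label{gilp}
\max\Big\{k-1,\frac d2\Big\}\le\alpha_{k,d}\le\frac{dk+1}{k+1}.
\end{equation}
Erdo\u{g}an, Hart and Iosevich \cite{EHI13} obtained the upper bound $\frac{d+k+1}2$. It was lowered by a bounded amount in \cite{IPPS22,BFOPR26,BOP26}, and Pham, Shen and Xue \cite{PSX26} proved $\alpha_{d-1,d}\le d-1$. To our knowledge, no earlier exponent is smaller than $\frac{d+k}2-O(1)$. The exponent $\frac{d+k}2$ also appears over finite fields \cite{CEHIK12}. Thus the gap between the upper and lower bounds has been unbounded, and it is about $\frac d4$ when $k=\frac d2$.

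In this paper we show that the lower bound in \eqref{gilp} is the right one, up to an additive error of at most $1$. The loss of $\frac k2$ has a geometric source. If $\mu$ has dimension $s$, then the $\rho$-neighborhood of a $(k-1)$-plane may have mass as large as $\rho^{s-k+1}$. However, the planes that matter for simplices are spanned by typical points of $\mu$ itself, and for these planes the loss of $k-1$ in the exponent does not occur.

For a finite Borel measure $\mu$ put $\dH(\mu)=\inf\{\dH(A):\mu(A)>0\}$.

\begin{definition}
A measure is \emph{irreducible} if it gives zero mass to every hyperplane. For nondegenerate $\bz=(z^1,\dots,z^m)$, let $N_\bz$ be the orthogonal projection onto $\{z^2-z^1,\dots,z^m-z^1\}^\perp$. For $x$ outside the affine span of $\bz$, let $\pi_\bz(x)\in\PP^{d-1}$ be the line spanned by $N_\bz(x-z^1)$.
\end{definition}

Thus $\pi_\bz(x)$ records the $m$-plane through $\bz$ and $x$, and it ranges over a projective space of dimension $d-m$. The method rests on the next two theorems.

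\begin{theorem}\label{flats}
Let $\mu$ be an irreducible probability measure on $\R^d$ and let $1\le m<d$. Then for $\mu^m$-almost every $\bz$,
$$\dH(\pi_\bz\mu)\ge\min\{\dH(\mu),\,d-m\}.$$
\end{theorem}

\begin{theorem}\label{star}
Let $2\le k<d$, and let $\mu$ be an irreducible probability measure on $\R^d$ with
\begin{equation}\label{tau}
\dH(\mu)>\tau_{k,d}:=\max\Big\{k,\frac{d^2+d+k}{2d+1}\Big\}=
\begin{cases}k,&d\le 2k-1,\\[2pt] \frac d2+\frac{d+2k}{4d+2},& d\ge 2k-1.\end{cases}
\end{equation}
Then for $\mu^k$-almost every $(y^1,\dots,y^k)$, the image of $\mu$ under $x\mapsto(|x-y^1|,\dots,|x-y^k|)$ is absolutely continuous on $\R^k$.
\end{theorem}

Our main result is a consequence.

\begin{theorem}\label{main}
Let $2\le k<d$, and let $E\subset\R^d$ be compact with $\dH(E)>\tau_{k,d}$. Then $T_k(E)$ and $S_k(E)$ have positive measure, and this remains true with one vertex pinned at a suitable point of $E$. In particular,
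$$\max\Big\{k-1,\frac d2\Big\}\le\alpha_{k,d}\le\max\Big\{k,\frac{d+1}2\Big\}.$$
\end{theorem}

If the packing dimension $\dP(E)$ is under control, most of the remaining gap can be closed.

\begin{theorem}\label{regular}
Let $2\le k\le d$ and let $E\subset\R^d$ be compact. Then $T_k(E)$ and $S_k(E)$ have positive measure in each of the following cases.
\begin{enumerate}
\item[(i)] $2\dH(E)+\min\{\dH(E),d-k\}>d+\dP(E)$. This holds, in particular, if
$$d\ge2k\quad\text{and}\quad\dH(E)=\dP(E)>\frac d2.$$
\item[(ii)] $d\le2k-2$ and $\dH(E)=\dP(E)>k-1+\dfrac1{2k-d-1}$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $d=100$ and $k=50$, the upper bound in \eqref{gilp} exceeds $98$, and the exponents of size $\frac{d+k}2$ are near $75$. Theorem \ref{main} gives $50\le\alpha_{50,100}<50.5$. For fixed $k$ one has $\tau_{k,d}=\frac d2+\frac14+O(\frac 1d)$, which is also the size of the exponent in \cite{DZ19,DORZ23} for a single pinned distance.
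\end{remark}

\begin{remark}
We use two deep results: Ren's radial projection theorem \cite{Ren23}, which builds on Orponen, Shmerkin and Wang \cite{OSW24}, and the fractal restriction estimate of Du and Zhang \cite{DZ19}. We do not use \cite{OAI26}. Theorem \ref{flats} is an iteration of Ren's theorem. The idea of iterating radial projections to control spanned planes is due to Bright, Ortiz and Zakharov \cite{BOZ25}; see also \cite{BFIOP26} on volumes of simplices. The connection between pinned simplices and the paraboloid appears in \cite{IPPS22}, and weighted restriction estimates are applied to it in \cite{BOP26}. Our way of counting frequencies goes back to \cite{Falc82}. For Theorem \ref{regular} we linearize on small cubes as in \cite{Orp17,KS19,SW25}, and we combine $L^1$ and $L^2$ estimates as in \cite{GIOW20,GLW26,OAI26}. The analogue of part (i) for pinned distances in the plane is due to Liu; see \cite{GLW26}.
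\end{remark}

We do not determine $\alpha_{k,d}$ exactly. The following elementary bound limits the room for further improvement.

\begin{theorem}\label{lower}
For $2\le k\le d$ one has $\alpha_{k,d}\ge k-1+\frac1k$. This obstruction already occurs among sets of equal Hausdorff and packing dimension.
\end{theorem}

A measure is \emph{$s$-Frostman} if $\mu(B(x,r))\le Cr^s$ for all $x$ and $r$. A sequence of sets \emph{exhausts} a measure if it increases to a set of full measure. Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on the fixed measures, sets and exponents, but never on the scale or the frequency.

\section{Proof of Theorem \ref{flats}}

Recall that $\dH(\mu)$ is the essential infimum of the lower local dimension $\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}$; see \cite[Chap.~10]{Falc97}. Hence, if $s<\dH(\mu)$, then $\mu$ is exhausted by compact sets on which it is $s$-Frostman.

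The following is \cite[Theorem 1.13]{Ren23}, in the case where no plate is concentrated.

\begin{theorem}[Ren]\label{ren}
Let $l\in\{1,\dots,n-1\}$ and $l-1<\sigma<s\le l$. There are $K_0,\eta>0$ with the following property. Let $\nu_1,\nu_2$ be $s$-Frostman measures of mass at most $1$ in the unit ball of $\R^n$, with supports at distance $\sim1$. Let $K\ge K_0$ and $0<r_0\le1$, and suppose that the $r_0$-neighborhood of every affine $l$-plane has $(\nu_1+\nu_2)$-measure less than $K^{-1}$. Then there is a set $B$ with $\nu_1\times\nu_2(B)\lesssim K^{-\eta}$, uniformly in $K$ and $r_0$, such that
$$\nu_2(T\setminus B_w)\le C(K,r_0)\,r^\sigma$$
for every $w\in\operatorname{supp}\nu_1$ and every $r$-tube $T$ through $w$. Here $B_w=\{x:(w,x)\in B\}$.
\end{theorem}

We first treat projection from a single point. Let $\nu$ be an irreducible probability measure on $\PP^n$, $n\ge2$, and let $\nu_w$ be its image in $\PP^{n-1}$ under projection from $w$. The preimage of a hyperplane lies in a hyperplane, so $\nu_w$ is irreducible. We claim that
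\begin{equation}\label{onepoint}
\dH(\nu_w)\ge\min\{\dH(\nu),n-1\}\quad\text{for $\nu$-almost every }w.
\end{equation}

The hyperplane at infinity is null, so we may work in $\R^n$. We may also assume $\dH(\nu)>0$. Choose $0<\sigma<s<\min\{\dH(\nu),n-1\}$ with no integer in $[\sigma,s]$, and put $l=\lceil s\rceil\le n-1$. Since $\nu$ has no atoms, $\nu\times\nu$ is carried by countably many products $F_1\times F_2$ of disjoint compact sets such that $\nu_i=\nu|_{F_i}$ is $s$-Frostman and $\operatorname{diam}F_i\le\operatorname{dist}(F_1,F_2)$.

Fix one such product and rescale it as in Theorem \ref{ren}. By irreducibility and compactness, the largest $(\nu_1+\nu_2)$-measure of the $r_0$-neighborhood of an $l$-plane tends to $0$ with $r_0$. So the theorem applies for each large $K=2^i$, with $r_0$ depending on $i$, and it produces sets $B^i$ of summable measure. Thus, for almost every $w\in F_1$, the sets $F_2\setminus B^i_w$ cover almost all of $F_2$. The restriction of $\nu$ to each of these sets projects from $w$ to a $\sigma$-Frostman measure.

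Using all the products $F_1\times F_2$, we conclude that for almost every $w$ the measure $\nu_w$ vanishes on all sets of dimension less than $\sigma$. Letting $\sigma$ increase along a sequence proves \eqref{onepoint}.

Now regard $\mu$ as a measure on $\PP^d$. Project it from $z^1$, then from the image of $z^2$, and so on up to $z^m$. The composite map is $\pi_\bz$, up to a projective isomorphism of the target. Given $z^1,\dots,z^i$, the image of $z^{i+1}$ is distributed according to the current projected measure, which is irreducible. Hence $m$ applications of \eqref{onepoint}, together with Fubini's theorem, prove Theorem \ref{flats}. The description of $\dH$ by local dimensions shows that the sets of $\bz$ involved are measurable. \qed

\medskip

We shall use the theorem in the following form. Write $G(r)$ for the closed $r$-neighborhood of $G$.

\begin{lemma}\label{good}
Let $\mu$ be an irreducible $s$-Frostman probability measure on $\R^d$. Let $2\le N\le d+1$ and $\epsilon>0$, and put
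$$t_m=\min\{s,d-m\}-\epsilon.$$
Then $\mu^N$ is exhausted by compact, permutation invariant sets $G$ of nondegenerate tuples with the following property. Fix all entries of an $N$-tuple $\bx$ except one, denoted $x$, and let $\bz$ consist of $m\ge1$ of the fixed entries. If $r\ge0$ is small enough in terms of $G$, and $B\subset\PP^{d-1}$ is a ball of radius $\rho\in(0,1]$ with $\rho\ge r$, then
\begin{equation}\label{thin}
\mu\{x:\ \bx\in G(r),\ \pi_\bz(x)\in B\}\lesssim\rho^{t_m},
\end{equation}
uniformly in the fixed entries.
\end{lemma}

\begin{proof}
For $m=d$ the bound is trivial. By irreducibility, almost every tuple is nondegenerate. By Theorem \ref{flats}, almost every tuple also admits a constant $C$ such that
\begin{equation}\label{pointwise}
\mu\{x':\operatorname{dist}(\pi_\bz(x'),\pi_\bz(x))\le\rho\}\le C\rho^{t_m},\qquad 0<\rho\le1,
\end{equation}
for all choices of $\bz$ and $x$ among its entries. By inner regularity, we can exhaust $\mu^N$ by compact symmetric sets $G$ of such tuples, with $C$ bounded on each $G$.

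For small $r$ the tuples in $G(r)$ are uniformly nondegenerate, so $\pi_\bz(x)$ is a Lipschitz function of $(\bz,x)$ there. If the set in \eqref{thin} is nonempty, choose a point of it and a tuple of $G$ within distance $r$ of the resulting $\bx$. Let $\bz_*,x_*$ be the corresponding entries of that tuple. Every $x$ in the set then has $\pi_{\bz_*}(x)$ within $O(\rho)$ of $\pi_{\bz_*}(x_*)$, and \eqref{pointwise} applies.
\end{proof}

\section{Proofs of Theorem \ref{star} and Theorem \ref{main}}\label{secmain}

For $x\in\R^d$ let $\tilde x=(x,|x|^2)$. Write
$$\mathcal Ef(\zeta)=\int e^{-i\zeta\cdot\tilde x}f(x)\,dx,\qquad\zeta=(\xi,\tau)\in\R^d\times\R,$$
and define $\mathcal E\mu$ in the same way for a measure $\mu$. We need the following estimate \cite[Theorem 2.3]{DZ19}.

\begin{theorem}[Du and Zhang]\label{dz}
Let $0<a\le d+1$ and $R\ge1$. Let $w$ be a measure on $B(0,R)\subset\R^{d+1}$ that gives mass at most $M\rho^a$ to every ball of radius $\rho>0$. Then for every $\epsilon'>0$ and every $f$ supported in the unit ball of $\R^d$,
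$$\int|\mathcal Ef|^2\,dw\le C_{\epsilon'}MR^{\frac a{d+1}+\epsilon'}\|f\|_2^2.$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{star}]
By exhaustion and rescaling, we may assume that $\mu$ is supported in $B(0,\frac12)$ and is $s$-Frostman with $s>\tau_{k,d}$. Let $G$ be as in Lemma \ref{good} with $N=k$, and put $t=t_{k-1}=\min\{s,d-k+1\}-\epsilon$. The quantity
$$\gamma=s+t-d-\frac{t+k}{d+1}$$
equals $\frac{(2d+1)s-d^2-d-k}{d+1}$ when $t=s$, and equals $s-k$ when $t=d-k+1$. Both values are positive by \eqref{tau}, so we may fix $\epsilon$ with $\gamma>0$ and $t>0$.

For $\by=(y^1,\dots,y^k)$, let $\nu_\by$ be the image of $\mu$ under $x\mapsto(|x-y^i|^2)_{i\le k}$. We shall show that for $R\ge2$,
\begin{equation}\label{shell}
\int_G\int_{R\le|S|_\infty\le2R}|\widehat{\nu_\by}(S)|^2\,dS\,d\mu^k(\by)\lesssim R^{-\gamma/2}.
\end{equation}
Summing over dyadic $R$ then gives $\nu_\by\in L^2(\R^k)$ for almost every $\by\in G$. This proves the theorem, because the sets $G$ exhaust $\mu^k$ and taking square roots preserves absolute continuity.

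By symmetry, it is enough to treat the part of \eqref{shell} where $|S_k|=|S|_\infty$. Expanding the squares gives
$$|\widehat{\nu_\by}(S)|=|\mathcal E\mu(\zeta)|,\qquad\zeta=\zeta(\by,S)=\sum_{i=1}^kS_i\,(-2y^i,1).$$
So this part equals $\int|\mathcal E\mu|^2dw$, where $w$ is the image under $\zeta$ of the measure $dS\,d\mu^k(\by)$ on the region in question. The measure $w$ is supported in $B(0,CR)$. We claim that every ball $B_\rho$ of radius $\rho$ satisfies
\begin{equation}\label{weight}
w(B_\rho)\lesssim R^{-t}\rho^{t+k}.
\end{equation}
To see this, fix $\bz=(y^1,\dots,y^{k-1})$ and write $\zeta(\by,S)=(\xi,\tau)$. Then $\xi+2\tau y^1=-2\sum_iS_i(y^i-y^1)$, and therefore
$$N_\bz(\xi+2\tau y^1)=-2S_kN_\bz(y^k-y^1).$$
For $\by\in G$ the right side has length $\gtrsim R$. When $\zeta\in B_\rho$, the left side lies in a fixed ball of radius $O(\rho)$. Hence $\pi_\bz(y^k)$ lies in a fixed ball of radius $O(\rho/R)$. By \eqref{thin} with $r=0$, this confines $y^k$ to a set of measure $\lesssim(\rho/R)^t$. For each $\by\in G$, the vectors $(-2y^i,1)$ are uniformly linearly independent, so $S$ is confined to a set of measure $\lesssim\rho^k$. This proves \eqref{weight}.

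It remains to replace $\mu$ by $L^2$ functions. Let $\psi\ge0$ be a smooth function of integral $1$ supported in the unit ball, and put $\psi_R=R^d\psi(R\,\cdot)$. In the identity
$$e^{-i\zeta\cdot\tilde x}=\int e^{-i\zeta\cdot\tilde v}\,e^{i\zeta\cdot(\tilde v-\tilde x)}\,\psi_R(v-x)\,dv,$$
expand the second exponential in a power series and integrate against $d\mu(x)$. The result is
$$\mathcal E\mu(\zeta)=\sum_\beta\frac{(i\zeta/R)^\beta}{\beta!}\,\mathcal Ef_\beta(\zeta),\qquad f_\beta(v)=\int\big(R(\tilde v-\tilde x)\big)^\beta\psi_R(v-x)\,d\mu(x),$$
where $\beta$ runs over multi-indices. Here $|f_\beta|\le C^{|\beta|}\psi_R*\mu$. The Frostman condition gives $\|\psi_R*\mu\|_2^2\le\|\psi_R*\mu\|_\infty\lesssim R^{d-s}$. Apply Theorem \ref{dz} to each $f_\beta$, with $a=t+k\le d+1$ and $M\lesssim R^{-t}$, and sum the series in $L^2(w)$. We obtain
$$\int|\mathcal E\mu|^2\,dw\lesssim R^{-t+\frac{t+k}{d+1}+\epsilon'+d-s}=R^{-\gamma+\epsilon'}.$$
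Taking $\epsilon'=\gamma/2$ proves \eqref{shell}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Frostman's lemma, $E$ supports an $s$-Frostman probability measure $\mu$ with $s>\tau_{k,d}$. Choose an affine subspace of positive measure whose dimension $d'$ is as small as possible. Then $d'\ge s>k$, and the restriction of $\mu$ to this subspace is irreducible in it. Since $\tau_{k,d'}\le\tau_{k,d}$, we may assume that $d'=d$ and that $\mu$ is irreducible.

Marginals of an absolutely continuous measure are absolutely continuous. So Theorem \ref{star} shows that, for $1\le i\le k$ and almost every $(x^0,\dots,x^{i-1})$, the distances from a $\mu$-random point $x^i$ to $x^0,\dots,x^{i-1}$ have an absolutely continuous joint law.

Fix a typical $x^0$, and let $x^1,\dots,x^k$ be independent with law $\mu$. We show by induction on $i$ that the edge lengths of $(x^0,\dots,x^i)$ have an absolutely continuous joint law. The case $i=1$ was just noted. Let $A\subset\R^{\binom i2}\times\R^i$ be a Borel null set. Then the slice $A_{\mathbf t}\subset\R^i$ is null for Lebesgue almost every $\mathbf t$. By the induction hypothesis, the edge vector of $(x^0,\dots,x^{i-1})$ is almost surely such a $\mathbf t$. By the preceding paragraph, the $i$ new edges then almost surely avoid $A_{\mathbf t}$. This completes the induction.

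The simplex $(x^0,\dots,x^k)$ is almost surely nondegenerate. Hence the part of $T_k(E)$ pinned at $x^0$ carries an absolutely continuous probability measure, and so it has positive measure. By polar coordinates, the same is true of its image in $S_k(E)$.
\end{proof}

\begin{remark}
The last argument applies to any finite graph whose vertices can be ordered so that each has at most $k$ earlier neighbors. If $\dH(E)>\tau_{k,d}$, then the vectors of edge lengths of such a graph, with vertices in $E$, form a set of positive Lebesgue measure.
\end{remark}

\section{Proof of Theorem \ref{regular}}

Fix a small $\epsilon>0$, and put $s=\dH(E)-\epsilon$ and $u=\dP(E)+\epsilon$. The set $E$ supports an $s$-Frostman measure, and it is a countable union of compact sets of upper box dimension less than $u$. So $E$ supports a probability measure $\mu$ such that
\begin{equation}\label{su}
\mu(B(x,r))\lesssim r^s,\qquad\operatorname{supp}\mu\text{ meets }\lesssim r^{-u}\text{ dyadic cubes of side }r\le1.
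\end{equation}
As in Section \ref{secmain}, we pass to a minimal affine subspace of positive measure and assume that $\mu$ is irreducible. In both cases of the theorem $s>k-1$, so this subspace has dimension at least $k$. Moreover, both hypotheses only improve when $d$ decreases.

Let $G$ be a set of positive measure given by Lemma \ref{good} with $N=k+1$. Fix $\theta\in(\frac12,1)$, and for large $n$ put
$$r=2^{-\lfloor\theta n\rfloor},\qquad L=2^nr,\qquad G_n=G\big(r\sqrt{d(k+1)}\big).$$
Both $L^{-1}$ and $Lr$ decay exponentially in $n$. In particular, \eqref{thin} holds on $G_n$ for all radii $\rho\gtrsim L^{-1}$.

Let $x$ lie in a dyadic cube $Q$ of side $r$ with $\mu(Q)>0$. Let $\lambda_x$ be the probability measure $\mu|_Q/\mu(Q)$, rescaled to the unit cube, and put
$$a_x=|\widehat{\lambda_x}|^2*(1+|\cdot|)^{-2d-1},\qquad\Lambda_x=r^s/\mu(Q).$$
Since $\lambda_x$ is supported in the unit cube, we have $|\widehat{\lambda_x}|^2\lesssim a_x\lesssim1$. Also $a_x(\xi)\lesssim a_x(\xi')$ whenever $|\xi-\xi'|\lesssim1$. By \eqref{su}, $\lambda_x$ gives mass $\lesssim\Lambda_x\rho^s$ to balls of radius $\rho$. By Plancherel's theorem, the integral of $|\widehat{\lambda_x}|^2$ over $\{|\xi|\le\ell\}$ is therefore $\lesssim\Lambda_x\ell^{d-s}$ for all $\ell\ge1$. Together with the second half of \eqref{su}, this gives
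\begin{equation}\label{energy}
\int_{|\xi|\le\ell}a_x(\xi)\,d\xi\lesssim\Lambda_x\ell^{d-s}\quad(\ell\ge1),\qquad\int\Lambda_x\,d\mu(x)\lesssim r^{s-u}.
\end{equation}

Our first lemma reduces absolute continuity to a linear problem.

\begin{lemma}\label{linear}
Write $\bx=(x^0,\dots,x^k)=(X,Y)$, where $X=(x^0,\dots,x^p)$ and $Y$ may be empty. Let $\Phi:(\R^d)^{k+1}\to\R^K$ be a polynomial map. For $S\in\R^K$ put $\xi_i=\nabla_{x^i}(S\cdot\Phi)(\bx)$, and define
$$I_n(\bx)=\int_{L/2\le|S|\le2L}\ \prod_{i=0}^p|\widehat{\lambda_{x^i}}(\xi_i)|^2\,dS.$$
Suppose that $\int_{G_n}\min\{1,I_n\}\,d\mu^{k+1}$ decays exponentially in $n$. Then for almost every $Y$, the restriction of $\mu^{p+1}$ to $G_Y=\{X:(X,Y)\in G\}$ has an absolutely continuous image under $\Phi(\cdot,Y)$.
\end{lemma}

\begin{proof}
Fix $Y$. Let $U_n$ be the union of the dyadic cubes of side $r$ in $(\R^d)^{p+1}$ that meet $G_Y$, and let $\nu_n$ be the image of $\mu^{p+1}|_{U_n}$. The sets $U_n$ decrease to $G_Y$, so the measures $\nu_n$ decrease to the measure $\nu$ in question. Let $\psi$ be a Schwartz function with $\widehat\psi(S)=1$ for $|S|\le1$ and $\widehat\psi(S)=0$ for $|S|\ge2$. Put $\psi_n=2^{nK}\psi(2^n\cdot)$ and $P_n=\psi_n-\psi_{n-1}$. Then $\psi_n*\nu_n\to\nu$ weakly, and
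$$\psi_n*\nu_n-\psi_{n-1}*\nu_{n-1}=P_n*\nu_n+\psi_{n-1}*(\nu_n-\nu_{n-1}).$$
The last terms have summable $L^1$ norms, because the $\nu_n$ decrease. So it suffices to show that $\sum_n\|P_n*\nu_n\|_1<\infty$.

Let $\mathbf Q$ be a cube of $U_n$ of positive measure, and let $X\in\mathbf Q$. Let $\omega$ be the image under $\Phi(\cdot,Y)$ of the normalized restriction of $\mu^{p+1}$ to $\mathbf Q$. Let $\omega'$ be the image of the same measure under the first order Taylor polynomial of $\Phi(\cdot,Y)$ at $X$. The two maps differ by $O(r^2)$ on $\mathbf Q$, so
$$\|P_n*(\omega-\omega')\|_1\lesssim r^2\|\nabla P_n\|_1\lesssim Lr.$$
The measure $\omega'$ is supported in a ball of radius $O(r)$, and $|\widehat{\omega'}(S/r)|=\prod_i|\widehat{\lambda_{x^i}}(\xi_i)|$. The $L^1$ norm of $P_n$ outside $B(0,r)$ is $O(L^{-1})$. By the Cauchy-Schwarz inequality and Plancherel's theorem,
$$\|P_n*\omega'\|_1\lesssim r^{K/2}\|P_n*\omega'\|_2+L^{-1}\lesssim I_n(X,Y)^{1/2}+L^{-1}.$$
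The left side is also $O(1)$. Averaging over $X\in\mathbf Q$ and summing over $\mathbf Q$ gives
$$\|P_n*\nu_n\|_1\lesssim\int_{U_n}\min\{1,I_n(X,Y)\}^{1/2}\,d\mu^{p+1}(X)+Lr+L^{-1}.$$
Since $U_n\times\{Y\}\subset G_n$, the hypothesis makes the right side summable for almost every $Y$.
\end{proof}

The second lemma estimates the contribution of a single vertex.

\begin{lemma}\label{onevertex}
Let $x,y^1,\dots,y^m$ be $m+1\ge2$ of the entries of $\bx$, and let $1\le\ell\lesssim L$. Then
$$\int_{G_n}\int_{S\in\R^m,\ |S|\sim\ell}a_x\Big(2\sum_{i=1}^mS_i(x-y^i)\Big)\,dS\,d\mu^{k+1}(\bx)\lesssim r^{s-u}\ell^{d-s-t_m}.$$
\end{lemma}

\begin{proof}
By symmetry we may assume $|S_m|\gtrsim\ell$. Fix all entries except $y^m$, and put $\bz=(x,y^1,\dots,y^{m-1})$. The argument $\xi$ of $a_x$ satisfies $N_\bz\xi=-2S_mN_\bz(y^m-x)$, which has length $\gtrsim\ell$. So if $\xi$ lies in a given unit cube, then $\pi_\bz(y^m)$ lies in a given ball of radius $O(\ell^{-1})$. For each $y^m$, the vector $S$ lies in a ball of radius $O(1)$. By \eqref{thin}, these pairs $(y^m,S)$ have measure $\lesssim\ell^{-t_m}$. Now sum over the unit cubes in $\{|\xi|\lesssim\ell\}$ and use \eqref{energy}.
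\end{proof}

\begin{proof}[Proof of part (i)]
Apply Lemma \ref{linear} with $p=0$ and $\Phi(\bx)=(|x^0-x^i|^2)_{1\le i\le k}$. By Lemma \ref{onevertex},
$$\int_{G_n}I_n\,d\mu^{k+1}\lesssim r^{s-u}L^{d-s-t_k}\sim2^{-n[(1-\theta)(s+t_k-d)-\theta(u-s)]}.$$
For small $\epsilon$ the hypothesis gives $2s+t_k>d+u$. So the bracket is positive when $\theta$ is close to $\frac12$. Letting $G$ exhaust $\mu^{k+1}$, we find that $\mu$ satisfies the conclusion of Theorem \ref{star}. The induction in the proof of Theorem \ref{main} finishes the argument.
\end{proof}

Below dimension $k$ a single free vertex cannot suffice, and in part (ii) all the vertices will vary. It helps to think of $S$ as a system of tensions along the edges, and of $\xi_i$ as the resulting force at $x^i$. The forces at $j$ of the vertices constrain the position of another vertex, because the torques must balance.

\begin{proof}[Proof of part (ii)]
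If $\dH(E)>k$, then part (i) applies. So assume $k-1<s<k$. Put
$$j=2k-d-1,\qquad m=k-j=d-k+1.$$
Then $1\le j,m\le k-1$ and $t_m=k-1-\epsilon$. Take $\theta=\frac23$, so that $r^{s-u}\sim L^{4\epsilon}$. In exponents, the constant in $O(\epsilon)$ will depend only on $k$. We apply Lemma \ref{linear} with $p=k$ and $\Phi(\bx)=(|x^i-x^l|^2)_{i<l}$. With the convention $S_{li}=S_{il}$, we have
$$\xi_i=2\sum_{l\ne i}S_{il}(x^i-x^l).$$

\emph{Step 1: removing bad tuples.} Since $2s>d$, we have $d-s-t_q\le\max\{0,q-s\}+\epsilon$ for $1\le q\le k$. Fix a large constant $C_1$ depending on $G$. Sum Lemma \ref{onevertex} over dyadic $\ell$ and apply Markov's inequality. This gives a symmetric set $G_n'\subset G_n$ with $\mu^{k+1}(G_n\setminus G'_n)\lesssim L^{-\epsilon}$ and the following property. For $\bx\in G'_n$, every index $i$, and every set $J$ of other indices,
\begin{equation}\label{stars}
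\int_{S\in\R^J,\ |S|\le C_1L}a_{x^i}\Big(2\sum_{l\in J}S_l(x^i-x^l)\Big)\,dS\lesssim
\begin{cases}L^{O(\epsilon)},&|J|\le k-1,\\ L^{k-s+O(\epsilon)},&|J|=k.\end{cases}
\end{equation}

We also need a translated version. For $\bx\in G_n'$, $|J|\le k-1$ and every $\eta\in\R^d$,
\begin{equation}\label{shifted}
\int_{S\in[-2L,2L]^J}\Big|\widehat{\lambda_{x^i}}\Big(\eta+2\sum_{l\in J}S_l(x^i-x^l)\Big)\Big|^2dS\lesssim L^{O(\epsilon)}.
\end{equation}
Indeed, majorize the indicator of the box by $\varphi(S/L)$, where $\varphi\ge0$ has compact support and $\widehat\varphi\ge0$. After expanding the square, we get the integral of $e^{-i\eta\cdot(v-v')}$ times a nonnegative kernel against $d\lambda_{x^i}(v)\,d\lambda_{x^i}(v')$. This is largest when $\eta=0$, and then \eqref{stars} applies.

\emph{Step 2: integrating out the edges that avoid $x^1,\dots,x^j$.} By symmetry it is enough to treat the part $I'_n$ of $I_n$ where $|S_{01}|\gtrsim L$. Enlarge the range of all the other variables to $[-2L,2L]$, and bound the factor with index $k$ by $1$. Then, for $i=k-1,\dots,j+1$ in turn, integrate in the variables $S_{il}$ with $l>i$. At that stage these variables occur only in the factor with index $i$, so \eqref{shifted} applies. After this, the $m$ variables $S_{0l}$ with $l>j$ occur only in the factor with index $0$, and \eqref{shifted} applies once more. Hence, for $\bx\in G'_n$,
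\begin{equation}\label{reduced}
I'_n(\bx)\lesssim L^{O(\epsilon)}\int_{|S'|\lesssim L,\ |S_{01}|\gtrsim L}\ \prod_{i=1}^ja_{x^i}(\xi_i)\,dS',
\end{equation}
where $S'$ consists of the $S_{il}$ with at least one index in $\{1,\dots,j\}$.

\emph{Step 3: balancing the torques.} Fix $x^1,\dots,x^k$. Call $(x^0,S')$ admissible if $\bx\in G'_n$ and $S'$ lies in the range of \eqref{reduced}. We claim that for any lattice unit cubes $B_1,\dots,B_j\subset\R^d$,
\begin{equation}\label{multiplicity}
(\mu\times dS')\{(x^0,S')\text{ admissible}:\ \xi_i\in B_i\text{ for }1\le i\le j\}\lesssim L^{2-k+\epsilon}.
\end{equation}
The edges at $x^i$ are uniformly linearly independent. So for fixed $x^0$, the condition $\xi_i\in B_i$ determines every $S_{il}$ up to $O(1)$. It remains to bound the measure of the possible $x^0$.

Let $\bz=(x^{j+1},\dots,x^k)$, which has $m$ entries, and put $v_i=N_\bz(x^i-x^k)$. Then $v_l=0$ for $l>j$, and $v_0,\dots,v_j$ are uniformly linearly independent. Since $N_\bz\xi_i=2\sum_{l\ne i}S_{il}(v_i-v_l)$ and $S_{il}=S_{li}$, we have
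$$\sum_{i=1}^jv_i\wedge N_\bz\xi_i=2\,v_0\wedge\sum_{i=1}^jS_{0i}v_i.$$
The cubes $B_i$ determine the left side up to $O(1)$. The right side is a simple $2$-vector of norm $\gtrsim|S_{01}|\gtrsim L$. Therefore the $2$-plane that it spans, which contains $v_0$, is determined up to an angle $O(L^{-1})$. In other words, $\pi_\bz(x^0)$ lies within $O(L^{-1})$ of a fixed projective line. Cover this neighborhood by $O(L)$ balls of radius $L^{-1}$ and apply \eqref{thin}. The possible $x^0$ have measure $\lesssim L^{1-t_m}=L^{2-k+\epsilon}$, which proves \eqref{multiplicity}.

\emph{Step 4: summing over the cubes.} All the $\xi_i$ lie in the $k$-dimensional space $V(x^0)$ spanned by the edges of $\bx$. With $\bz'=(x^1,\dots,x^k)$, we have
$$N_{\bz'}\xi_1=-2S_{01}N_{\bz'}(x^0-x^1),$$
and this vector has length $\gtrsim L$. So the cube $B_1$ alone determines $V(x^0)$ up to an angle $O(L^{-1})$.

Fix a cube $B_1$ that occurs for some admissible pair $(x^0_*,S'_*)$. Any cubes $B_2,\dots,B_j$ that occur together with $B_1$ lie within $O(1)$ of $V(x^0_*)\cap B(0,CL)$. Apply \eqref{stars} with $|J|=k$ to the tuple $(x^0_*,x^1,\dots,x^k)\in G'_n$. It shows that, for each $i$ with $2\le i\le j$, the sum of $\sup_{B_i}a_{x^i}$ over these cubes is $\lesssim L^{k-s+O(\epsilon)}$. By \eqref{energy}, the sum of $\sup_{B_1}a_{x^1}$ over all the cubes $B_1$ that occur is $\lesssim\Lambda_{x^1}L^{d-s}$.

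Combine these bounds with \eqref{reduced} and \eqref{multiplicity}, and integrate in $x^1,\dots,x^k$ using \eqref{energy}. Since $d-2k+2=1-j$, we obtain
$$\int_{G'_n}I_n\,d\mu^{k+1}\lesssim L^{(2-k)+(d-s)+(j-1)(k-s)+O(\epsilon)}=L^{1-j(s-k+1)+O(\epsilon)}.$$
By hypothesis, the exponent is negative when $\epsilon$ is small. As $\mu^{k+1}(G_n\setminus G'_n)\lesssim L^{-\epsilon}$, Lemma \ref{linear} shows that the image of $\mu^{k+1}|_G$ under $\Phi$ is absolutely continuous. It is nonzero, so $T_k(E)$ and $S_k(E)$ have positive measure.
\end{proof}

\section{Sharpness of the exponents}

We first prove Theorem \ref{lower}. For an integer $q\ge2$, let $b=(2q)^k$ and
$$A=\Big\{\sum_{i\ge1}c_ib^{-i}:\ c_i\in\{0,\dots,q-1\}\Big\},\qquad E=[0,1]^{k-1}\times A\times\{0\}^{d-k}.$$
Then $\dH(E)=\dP(E)=k-1+\frac{\log q}{k\log(2q)}$, which tends to $k-1+\frac1k$ as $q\to\infty$. The set $A-A$ uses only $2q-1$ digits, so its upper box dimension is less than $\frac1k$.

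For $x^0,\dots,x^k\in E$, the Gram matrix of the vectors $x^i-x^0$ has the form $W+hh^T$. Here $W$ is a singular symmetric $k\times k$ matrix with bounded entries, and $h\in(A-A)^k$. The singular matrices form an algebraic hypersurface, and $(A-A)^k$ has upper box dimension less than $1$. So the Gram matrices form a set of dimension less than $\binom{k+1}2$. The squared edge lengths are an invertible linear function of the Gram matrix, and hence $T_k(E)$ has measure zero. This proves the theorem. For $k=2$ it recovers the bound $\frac32$ of Erdo\u{g}an and Iosevich recorded in \cite{GILP15}. \qed

\medskip

The exponent $k$ in Theorem \ref{star} cannot be lowered, because a Lipschitz image of a set of dimension less than $k$ is null in $\R^k$. Thus that theorem is sharp for all $d\le2k-1$.

For simplices, \eqref{gilp} and Theorems \ref{main} and \ref{lower} give
$$\frac d2\le\alpha_{k,d}\le\frac d2+\frac{d+2k}{4d+2}\quad(d\ge2k-1),\qquad k-1+\frac1k\le\alpha_{k,d}\le k\quad(d\le2k-2).$$
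Among sets of equal Hausdorff and packing dimension, the threshold for $d\le2k-2$ lies between $k-1+\frac1k$ and $k-1+\frac1{2k-d-1}$. So even the second order term has the correct size when $d\le(2-c)k$, with $c>0$ fixed and $k$ large.

Falconer's examples do not have equal Hausdorff and packing dimension, and we do not claim that $\frac d2$ is optimal within that class. For arbitrary compact sets and $2\le k<d$, it remains open whether $\alpha_{k,d}=\max\{\frac d2,\,k-1+\frac1k\}$.

\begin{thebibliography}{99}

\bibitem{BFIOP26} T. Borges, B. Foster, A. Iosevich, Y. Ou and E. Palsson, \emph{Pinned simplex volumes from thin sets in Euclidean spaces}, arXiv:2611.21833.

\bibitem{BFOPR26} T. Borges, B. Foster, Y. Ou, E. Palsson and F. Romero Acosta, \emph{Falconer-type results for any finite graph with multiple pins}, arXiv:2603.01954.

\bibitem{BOP26} T. Borges, Y. Ou and M. Pasquariello, \emph{From weighted paraboloid restriction to $k$-stars and distance graphs}, preprint (2026).

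\bibitem{BOZ25} P. Bright, A. Ortiz and D. Zakharov, \emph{A continuum Beck-type theorem for hyperplanes}, arXiv:2510.10907.

\bibitem{BIY26} W. Burstein, A. Iosevich and A. Yavicoli, \emph{Falconer's conjecture through descent and chaining}, arXiv:2611.14867.

\bibitem{CEHIK12} J. Chapman, M. B. Erdo\u{g}an, D. Hart, A. Iosevich and D. Koh, \emph{Pinned distance sets, $k$-simplices, Wolff's exponent in finite fields and sum-product estimates}, Math. Z. \textbf{271} (2012), 63--93.

\bibitem{DORZ23} X. Du, Y. Ou, K. Ren and R. Zhang, \emph{New improvement to Falconer distance set problem in higher dimensions}, arXiv:2309.04103.

\bibitem{DZ19} X. Du and R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. \textbf{189} (2019), 837--861.

\bibitem{EHI13} M. B. Erdo\u{g}an, D. Hart and A. Iosevich, \emph{Multiparameter projection theorems with applications to sums-products and finite point configurations in the Euclidean setting}, Springer Proc. Math. Stat. \textbf{25} (2013), 93--103.

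\bibitem{Falc82} K. J. Falconer, \emph{Hausdorff dimension and the exceptional set of projections}, Mathematika \textbf{29} (1982), 109--115.

\bibitem{Falc85} K. J. Falconer, \emph{On the Hausdorff dimensions of distance sets}, Mathematika \textbf{32} (1985), 206--212.

\bibitem{Falc97} K. J. Falconer, \emph{Techniques in Fractal Geometry}, Wiley, 1997.

\bibitem{GLW26} S. Gan, B. Liu and S. Wu, \emph{Lebesgue measure of distance sets and $L^2$ ball inflation}, arXiv:2610.05015.

\bibitem{GGIP15} L. Grafakos, A. Greenleaf, A. Iosevich and E. Palsson, \emph{Multilinear generalized Radon transforms and point configurations}, Forum Math. \textbf{27} (2015), 2323--2360.

\bibitem{GI12} A. Greenleaf and A. Iosevich, \emph{On triangles determined by subsets of the Euclidean plane, the associated bilinear operators and applications to discrete geometry}, Anal. PDE \textbf{5} (2012), 397--409.

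\bibitem{GILP15} A. Greenleaf, A. Iosevich, B. Liu and E. Palsson, \emph{A group-theoretic viewpoint on Erd\H os-Falconer problems and the Mattila integral}, Rev. Mat. Iberoam. \textbf{31} (2015), 799--810.

\bibitem{GIOW20} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{ILLLR26} K. Inami, J. Li, Y. Liang, B. Liu and F. Romero Acosta, \emph{On the proof of Falconer distance conjecture}, arXiv:2611.13789.

\bibitem{IPPS22} A. Iosevich, M.-Q. Pham, T. Pham and C.-Y. Shen, \emph{Pinned simplices and connections to product of sets on paraboloids}, arXiv:2208.09841.

\bibitem{KS19} T. Keleti and P. Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. \textbf{29} (2019), 1886--1948.

\bibitem{OAI26} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint (2026), github.com/openai/math.

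\bibitem{Orp17} T. Orponen, \emph{On the distance sets of Ahlfors-David regular sets}, Adv. Math. \textbf{307} (2017), 1029--1045.

\bibitem{OSW24} T. Orponen, P. Shmerkin and H. Wang, \emph{Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem}, Geom. Funct. Anal. \textbf{34} (2024), 164--201.

\bibitem{PSX26} T. Pham, C.-Y. Shen and B. Xue, \emph{Distribution of simplices in the discrete and continuous settings}, arXiv:2608.01274.

\bibitem{Ren23} K. Ren, \emph{Discretized radial projections in $\R^d$}, arXiv:2309.04097.

\bibitem{SW25} P. Shmerkin and H. Wang, \emph{On the distance sets spanned by sets of dimension $d/2$ in $\R^d$}, Geom. Funct. Anal. \textbf{35} (2025), 283--358.

\end{thebibliography}

\end{document}
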